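# Global smooth solutions of the 2-D relativistic membrane equation near minimal surfaces of finite total curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small solutions of 2-D quasilinear wave equations with null conditions are known to exist globally in the plane and outside a fixed star-shaped obstacle. We replace the obstacle by the core of a large stationary solution, which traps rays, deforms and moves. For the relativistic membrane equation in $\mathbb R^{1+3}$, we prove that every nondegenerate complete minimal surface of finite total curvature with embedded ends is asymptotically stable, modulo translations, along a Lipschitz manifold of data whose codimension is the Morse index. The genus and the number of ends are arbitrary, and no symmetry is assumed. An equivariant version covers the Costa–Hoffman–Meeks surfaces under one reflection. The main tools are a polynomial resolvent bound derived from the fractal uncertainty principle, pointwise estimates that need no weighted vector fields, and an equation of motion with memory for the core.

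## 1. Introduction

A relativistic membrane is a family of immersions $X(t,\cdot):\Sigma\to\mathbb R^3$ sweeping out a timelike hypersurface of zero mean curvature in $\mathbb R^{1+3}$. Where it is the graph of a function $\varphi(t,x)$, $x\in\mathbb R^2$, it obeys
$$
\Box\varphi=Q(\varphi):=-\frac{\partial^\mu\varphi\,\partial^\nu\varphi\,\partial^2_{\mu\nu}\varphi}{1+\partial^\mu\varphi\,\partial_\mu\varphi}.\tag{1.1}
$$
Here $\Box=\partial_t^2-\Delta$, and indices are raised by $\mathrm{diag}(-1,1,1)$. This 2-D quasilinear wave equation satisfies both null conditions. The stationary membranes are the minimal surfaces, and we study their stability.

Let $F:\Sigma\to\mathbb R^3$ be a complete, connected, oriented, non-flat minimal immersion of finite total curvature, each of whose ends is embedded. After a dilation, $\Sigma$ consists of a compact core and $k$ graphs $y+\varphi^0_j(y)n_j$ over $\{y\in n_j^\perp:|y|\ge1\}$. The unit normal $\nu$ tends to $n_j$ on the $j$-th end, and by [Sc],
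$$
\varphi_j^0=a_j\log|y|+b_j+c_j\cdot y/|y|^2+O(|y|^{-2}).\tag{1.2}
$$
Fix a smooth vector field $n$ that equals $n_j$ on the $j$-th end and has $m:=n\cdot\nu>0$. Fix a smooth function $r\ge1/2$ that equals $|y|$ on the ends and is at most $1$ on the core. We prescribe
$$
X(0)=F+W_0n,\qquad \partial_tX(0)=W_1n.\tag{1.3}
$$

Let $\Gamma$ be a finite group of linear isometries, possibly trivial, acting on $\Sigma$ so that $F,\nu,n$ are equivariant. Let $L=\Delta_\Sigma+|A|^2$ be the Jacobi operator. We call $\Sigma$ *nondegenerate* if every bounded $\Gamma$-invariant solution of $Lf=0$ has the form $e\cdot\nu$ with $e\in\mathbb R^3$. Let $I$ be the number of positive eigenvalues of $L$ on invariant $L^2$ functions. For trivial $\Gamma$ this is the Morse index, which is finite [FC]. Put
$$
V=\{n_1,\dots,n_k\}^\perp,\qquad \mathcal U=\Big\{\alpha\in\mathbb R^k:\sum\alpha_jn_j=0\Big\}.
$$

For small $\alpha\in\mathcal U$, Lemma 2.1 gives a minimal surface $\Sigma_\alpha$ with the same $n_j$ and with logarithmic coefficients $a_j+\alpha_j$. For small $p=(\ell,\alpha,h)\in V\times\mathcal U\times V^\perp$, set $B=(1-\ell\ell^T)^{-1/2}$ and write $B^{-1}(\Sigma_\alpha+h)$ as $F+W_pn$. By Lorentz invariance, $t\ell+F+W_pn$ is a membrane.

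**Theorem 1.1.** *Let $\Sigma$ be nondegenerate and let $\delta,R_0>0$. There are $N,\varepsilon_0,C$ and an $I$-dimensional space $\mathcal Y$ of pairs of invariant $C_c^\infty$ functions with the following property. Let $(W_0,W_1)$ be smooth, invariant and supported in $\{r\le R_0\}$, with*
$$\|W_0\|_{H^{N+1}}+\|W_1\|_{H^N}=\varepsilon\le\varepsilon_0 .$$
*Then there is exactly one $\beta=(\beta_0,\beta_1)\in\mathcal Y$ with $|\beta|\le C\varepsilon$ for which the membrane with data $(W_0,W_1)+\beta$ is smooth for all $t\ge0$ and has the form*
$$X=\xi(t)+F+(W_{p(t)}+\psi)n,\qquad \xi(0)=0,\quad \xi'=\ell,$$
*with*
$$
|\ell|+|\alpha|\le\frac{C\varepsilon}{\log(2+t)},\qquad |h|\le C\varepsilon,\qquad |p'|\le\frac{C\varepsilon}{(2+t)\log^2(2+t)},\tag{1.4a}
$$
$$
|\psi|\le C\varepsilon\langle t\rangle^{\delta-1}\qquad\text{for }r\le10,\tag{1.4b}
$$
$$
|\partial\psi|+|\partial^2\psi|\le C\varepsilon\langle t\rangle^{\delta-1/2}\langle t-|x|\rangle^{-1/2}\qquad\text{for }|x|\le t+R.\tag{1.4c}
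$$
*Here $x=\xi(t)+y$ on the ends, $x=0$ on the core, and $R$ is a constant such that the membrane is unperturbed for $|x|\ge t+R$. The map $(W_0,W_1)\mapsto\beta$ is Lipschitz for the $H^1\times L^2$ norm.*

*In particular, $X(t)-\xi(t)$ converges in $C^2_{\rm loc}$ to a translate of $\Sigma$. Moreover,*
$$
\lim_{t\to\infty}\frac{\log t}{t}\,\xi(t)=\frac{\mathcal P}{\pi\sum a_j^2}+o(\varepsilon),\qquad \mathcal P=\mathrm{proj}_V\int_\Sigma m(W_1+\beta_1)\,\nu\,dA .\tag{1.5}
$$

**Remark 1.1.** With trivial $\Gamma$, nondegeneracy says that the nullity of $\Sigma$ has its least possible value, three. By [MR], this holds in genus zero for a generic Gauss map, and in any genus when the branch values of the Gauss map lie on a great circle. For example, the theorem applies without symmetry to the Jorge–Meeks $k$-noids [JM], with $I=2k-3$.

**Remark 1.2.** The Costa–Hoffman–Meeks surfaces have nullity four in every genus [Na, Mo]. The fourth Jacobi field comes from rotation about the axis and is odd under reflection in a vertical symmetry plane. The theorem therefore applies with $\Gamma$ generated by one such reflection. We do not treat these surfaces without symmetry, in which case the core can spin.

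**Remark 1.3.** If the $n_j$ span $\mathbb R^3$, then $\xi=0$: the ends pin the core. Otherwise a perturbation with momentum of size $\varepsilon$ along $V$ sends the core to infinity, although its speed tends to zero.

We recall the earlier work.

- For null-form equations in the plane, small data global existence is due to Alinhac [Al]. For the flat membrane see [Br, Li].
- Outside a planar obstacle, Kubo [Ku] treated cubic semilinear equations. Hou, Yin and Yuan [HYY1] solved the quadratic quasilinear Dirichlet problem for star-shaped obstacles, and their paper is our starting point. They later treated (1.1) outside a convex obstacle with the Neumann condition [HYY2]. Sharp lifespans are obtained in [DHY, HY]. All these results perturb the zero solution.
- The catenoid in $\mathbb R^3$ was treated in axial symmetry in [KL, DKSW]. Catenoids of dimension at least three were treated without symmetry in [LOS, OS, Ta].

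We know of no earlier nonlinear stability theorem for a non-flat minimal surface of finite total curvature that is not a catenoid. Three difficulties arise.

**• Fractal trapping.** In general $\Sigma$ carries infinitely many closed geodesics, and variables do not separate. We obtain a polynomial resolvent bound from the fractal uncertainty principle of Bourgain and Dyatlov [BD]. Its use in variable curvature comes from [DJN, Va, Tao], which prove sharper estimates for one fixed geometry. We need uniformity in $\alpha$, so we give a direct proof of the weaker bound.

**• A moving core.** When $V\ne0$, the translations along $V$ are zero-energy resonances. Such resonances produce $t/\log t$ growth for linear waves [CDY]. Thus no fixed stationary operator approximates the problem. We freeze the parameters on time windows of length $t^{1/10}$ and show that the solution varies slowly there. Matching the core to retarded potentials then gives Volterra equations for $\ell'$ and $\alpha'$. Similar memory terms are known for point charges in $2+1$ dimensions [HTF].

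**• Lack of commuting vector fields.** The rotation field used in [HYY1] is unavailable. We estimate the fundamental solution directly and use only unweighted energies.

The combination of cutoffs, weighted $L^\infty$ estimates and local decay follows [Ku, HYY1]. Commuting with $\partial_t$ and recovering space derivatives elliptically is as in [KSS]. Paying for lost derivatives with a growing top energy is as in [MS]. Shooting and modulation were used for catenoids in [DKSW, LOS].

Section 2 introduces the unknowns. Section 3 proves local decay for the linearized equation, and Section 4 gives pointwise estimates in the plane. Section 5 contains the energy estimates, and Section 6 closes the argument.

**Notations.**

- $\lambda(t)=(2+t)^{-1}\log^{-2}(2+t)$, $\ \mathfrak w=\langle t\rangle^{-1/2}\langle t-|x|\rangle^{-1/2}$, $\ \gamma=(1-|\ell|^2)^{-1/2}$.
- $R\ge40$ exceeds the support radius of the data, including $\mathcal Y$, by at least $2$. The *cone* is $\{t\ge-1,\ |x|\le t+R\}$, and there $u=t+R+1-|x|$. The *wave zone* is the part of the cone with $|x|\ge(t+R)/4$.
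- $\bar\partial=\nabla+(x/|x|)\partial_t$, and $E$ is the forward fundamental solution of $\Box$.
- $\chi(s)$ is smooth, vanishes for $s\le2$ and equals $1$ for $s\ge3$.
- The proofs are written for trivial $\Gamma$. In general, make all choices equivariantly and replace the function spaces and parameter spaces by their invariant parts.

## 2. The family of minimal surfaces and the choice of unknowns

The linearized equation for a displacement along $n$ is $(\partial_t^2-\mathcal L)w=0$, where $\mathcal L=m^{-1}Lm$. This operator is self-adjoint for $\langle f,g\rangle=\int fg\,m^2dA$. On an end,
$$
\mathcal L=\Delta+O(r^{-2})\nabla^2+O(r^{-3})\nabla.\tag{2.1}
$$
We use the same letters for $\Sigma_\alpha+h$, and write $J_e=e\cdot\nu/m$.

**Lemma 2.1.** *For small $\alpha\in\mathcal U$ there is a smooth family of minimal immersions $\Sigma_\alpha$ with logarithmic coefficients $a_j+\alpha_j$. Their ends satisfy (1.2) with a remainder $O(r^{-2}\log 2r)$, which may be differentiated by $\partial_\alpha$ and $r\nabla$. Furthermore:*

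*(a) For $q=(e,\alpha)\in\mathbb R^3\times\mathcal U$, let $J_q$ be the corresponding first variation of $\Sigma$ along $n$. Fix a vector-valued $Z\in C_c^\infty(\{r<2\})$ with $\langle J_q,Z\rangle=q$. For $0<\delta<1$, small $(\alpha,h)$ and bounded $f$,*
$$
\sup r^\delta(r^{-1}|f|+|\nabla f|)\lesssim\sup r^{1+\delta}|\mathcal Lf|+|\langle f,Z\rangle|.\tag{2.2}
$$

*(b) The operator $\mathcal L$ has exactly $I$ positive eigenvalues $\mu_i^2$, and they are bounded below uniformly in $\alpha$. The orthonormal eigenfunctions $Y_i$ decay exponentially.*

*(c) $\sum a_j^2>0$.*

*Proof.* The construction is standard; compare [PR]. We use Fredholm theory on manifolds with cylindrical ends [LM], in the variable $\log r$. For $s\notin\mathbb Z$, the operator $\mathcal L$ is Fredholm from functions $O(r^s)$ to functions $O(r^{s-2})$, in scale-invariant Hölder or uniformly local Sobolev norms. Its range is the annihilator of the Jacobi fields that are $O(r^{-s})$. A Jacobi field that is $O(r^{1-\delta})$ equals $\alpha_j\log r+\mathrm{const}+O(1/r)$ on the $j$-th end. Green's formula with $J_e$ shows that $\alpha\in\mathcal U$.

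Let $\chi_j$ be a cutoff to the $j$-th end, and let $0\le\chi_0\in C_c^\infty$ be nonzero. With $H$ the mean curvature, consider
$$
H\Big(F+\big(f+\textstyle\sum\chi_j(\alpha_j\log r+\tilde b_j)\big)n\Big)=\chi_0\,e\cdot\nu,\qquad f=O(r^{-1/2}).
$$
A Jacobi field $O(r^{1/2})$ that annihilates every $\mathcal L\chi_j$ has no logarithmic term, so it is a translation. The linearization in $(f,\tilde b,e)$ is therefore onto, and the implicit function theorem gives a solution smooth in $\alpha$. The integral of the mean curvature vector is a multiple of $\sum(a_j+\alpha_j)n_j=0$, which forces $e=0$. On an end the graph function has Laplacian $O(r^{-4})$, which gives the expansion.

Nondegeneracy now shows that the $J_q$ are all the Jacobi fields $O(r^{1-\delta})$. This proves (2.2) on $\Sigma$, and the estimate is stable under perturbation.

The form $\int|\nabla f|^2-|A|^2f^2$ is Fredholm on $H^1$ of the conformal compactification and depends continuously on $\alpha$. Its kernel at $\alpha=0$ consists of translations, which remain in the kernel. Its index is thus constant, and (b) follows. Finally, if all $a_j$ vanished, $F\cdot\nu$ would be a bounded Jacobi field. It would equal some $e\cdot\nu$, and $\Sigma$ would be a cone. ∎

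Since $\ell\perp n_j$, each end of $F+W_pn$ is the graph of
$$
\varphi_p(y)=a\log|By|+c\cdot\nabla\log|By|+b+\Psi_p(y),\qquad \Psi_p=O(r^{-2}\log 2r).\tag{2.3}
$$
Here $a=a_j+\alpha_j$, $b=b_j(\alpha)+h\cdot n_j$, and $c$ is smooth in $p$. We usually drop the index $j$.

We write the solution as $X=\xi(t)+F+Wn$. On an end it is the graph of
$$\varphi(t,x)=\varphi^0(y)+W(t,y),\qquad y=x-\xi(t).$$
Solve backward to time $-1$ with $\xi=0$, and multiply $W$ by a cutoff that vanishes for $t\le-1$ and equals $1$ near $t\ge0$. The equation then holds for all negative times, up to a compactly supported error $O(\varepsilon)$ in $-1\le t\le0$.

Choose $\rho_0\in C_c^\infty(1,2)$ with $\int\rho_0=1$ and $\int s\rho_0\,ds=0$. Define $q=(\xi+h,\alpha)$ by $q=0$ for $t\le0$ and
$$
q=\rho_0*\tilde q,\qquad \tilde q=q+\langle\psi,Z\rangle,\qquad \psi=W-W_p,\qquad p=(\xi',\alpha,h).\tag{2.4}
$$
This determines the smooth function $q$ one unit of time in advance. Standard local theory therefore applies to the quasilinear wave equation for $W$. The solution depends continuously on the data, and it continues while $\partial W$, $\partial^2W$ and $W|_{r\le2}$ stay small.

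## 3. Local decay for the linearized equation

All estimates in this section are uniform for small $\alpha$. We write $P_c$ for the projection orthogonal to the positive eigenspaces.

### 3.1. The trapped region

A set $\Omega\subset\mathbb R$ is *$\nu_0$-porous on scales $d$ to $1$* if every interval of length $l\in[d,1]$ contains an interval of length $\nu_0l$ that misses $\Omega$. We use the fractal uncertainty principle [BD] in the form of [DJN, §2.4]. If $\vartheta\in(1/2,1]$ and $\Omega_\pm$ are $\nu_0$-porous on scales $\hbar^\vartheta$ to $1$, then
$$
\|1_{\Omega_+}(x)\,1_{\Omega_-}(\hbar D)\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\le C\hbar^{c},\tag{3.1}
$$
where $C,c>0$ depend only on $\nu_0$ and $\vartheta$.

**Lemma 3.1.** *For each large $R_1$ there is $K_0$ such that, for all real $\sigma$,*
$$
\|f\|_{H^1(r\le2R_1)}\lesssim\langle\sigma\rangle^{K_0}\big(\|f\|_{L^2(2R_1\le r\le3R_1)}+\|(L+\sigma^2)f\|_{L^2(r\le3R_1)}\big).
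$$

*Proof.* Otherwise there is a sequence of counterexamples with $\alpha\to0$, along which the constant and the exponent tend to infinity. If $\sigma$ stays bounded, compactness and unique continuation give a contradiction. So let $\hbar=1/|\sigma|\to0$. Cut $f$ off in $2R_1<r<3R_1$ and normalize it. Then $\|f\|_{L^2}=1$ and $(\hbar^2L+1)f=O(\hbar^\infty)$.

*Step 1: a closed surface.* We embed $\{r\le3R_1\}$ in an Anosov surface; see [CEG] for a general theorem of this kind. In a conformal coordinate $\zeta$ on an end, the metric is $e^{2\phi_0}|d\zeta|^2$ with $\phi_0\to0$. The curvature of $\Sigma$ is negative off a finite set, so $\phi_0$ is strictly subharmonic for large $|\zeta|$.

Identify a geodesic disc in a closed hyperbolic surface with $\{|\zeta|<4R_2\}$. After scaling, its metric is $e^{2\phi_1(|\zeta|/R_2)}|d\zeta|^2$, where $\phi_1$ is increasing, independent of $R_2$, and zero at $2$. For $R_2\gg R_1$, a regularized maximum of the two exponents joins the metrics with negative curvature. Do this at each end. The result is a closed surface $\hat\Sigma$ whose curvature is negative off a finite set, so its geodesic flow is Anosov [Eb].

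Extend the metrics and potentials of $\Sigma_\alpha$ to $\hat\Sigma$ by a cutoff. The hyperbolicity constants are uniform along the sequence, as are the Hölder bounds for the stable and unstable bundles. Fix an open set $\mathcal O\Subset\hat\Sigma\setminus\{r\le3R_1\}$. Horocycles are dense. By compactness and continuity in the metric, there is a uniform $l_0$ such that every stable or unstable segment of length $l_0$ meets $S^*\mathcal O$.

Let $U=e^{it_*\hbar L}$, where $t_*$ is large and fixed, and let $\Theta$ be its canonical transformation. Then $Uf=e^{-it_*/\hbar}f+O(\hbar^\infty)$. At each $z\in S^*\hat\Sigma$ choose a symplectic chart, with uniform bounds, whose $x_1$ and $\xi_1$ axes are tangent at $z$ to the unstable and stable directions. The charts can be normalized so that $\Theta$, from $z$ to $\Theta z$, reads
$$
(x_1,\xi_1,x_2,\xi_2)\mapsto(\Lambda x_1,\ \xi_1/\Lambda,\ x_2+\xi_2/10,\ \xi_2)+O(|(x,\xi)|^2),\qquad \Lambda\ge2.\tag{3.2}
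$$
Let $\Lambda_i(z)$ be the product of the first $i$ factors $\Lambda$ along the orbit of $z$.

*Step 2: porosity.* Fix a small $\eta>0$ and put $d_*=\hbar^{1/2-\eta}$. Call $f$ *negligible* on a set if $\mathrm{Op}_\hbar(a)f=O(\hbar^\infty)$ for symbols $a\in S_{(1-\eta)/2}$ supported there. We refer to [Zw] for this calculus. By ellipticity, $f$ is negligible at distance $\ge d_*$ from $S^*\hat\Sigma$.

Suppose that $\Theta^lz\in S^*\mathcal O$ and $d_0:=c/\Lambda_l(z)\ge d_*$, where $c$ is small. We claim that $f$ is negligible on the box
$$|x_1|\le d_0,\qquad |(\xi_1,x_2,\xi_2)|\le e_0:=\hbar^{2/5}$$
at $z$. Apply $\Theta$ repeatedly, enlarging the image by $d_*$ each time. This gives boxes with sides
$$
d_{i+1}=\Lambda d_i+C(d_i^2+e_i^2+d_*),\qquad e_{i+1}=1.1\,e_i+C(d_i^2+e_i^2+d_*).
$$
By induction, $d_i\lesssim\Lambda_id_0$ and $e_i\le(5/4)^ie_0+d_i$ for $i\le l$. Since $2^l\le1/d_0$, the last box lies over a small neighborhood of $\mathcal O$, where $f=0$. For cutoffs $a_i$ to these boxes, the one-step Egorov theorem gives
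$$\|\mathrm{Op}_\hbar(a_i)f\|\le2\|\mathrm{Op}_\hbar(a_{i+1})f\|+O(\hbar^\infty)$$
uniformly in $i$. The claim follows.

Choose $l_1$ with $2^{l_1}\approx\hbar^{-2\eta}$. Choose $C_0\ge1$, independent of $\eta$, so that derivatives of $\Theta^{\pm l_1}$ of order $i$ are $O(\hbar^{-iC_0\eta})$. Put $\rho=\hbar^{1/2-4C_0\eta}$.

Fix any $z_*$ and work in the ball of radius $\rho$ in its chart. Take an interval of length $d\ge Cd_*$ on the unstable curve through $z_*$. Iterate its middle third until the length first exceeds $l_0$. By bounded distortion, the middle third contains a point $z$ to which the claim applies with $d_0\approx d$. Within the ball, the hypersurface $\{x_1=0\}$ of the chart at $z$ deviates from a level set of the coordinate $x_1$ at $z_*$ by $O(\rho^{1+c_1})$, where $c_1$ is the Hölder exponent. For small $\eta$ this is $o(d_*)$.

Thus, within the ball, $f$ is negligible outside a set $\{x_1\in\Omega\}$. Here $\Omega\subset[-\rho,\rho]$ is porous on scales $Cd_*$ to $1$, with a uniform constant. Reversing time gives the same statement for $\xi_1$.

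*Step 3: passing below the scale $\hbar^{1/2}$.* By a microlocal partition of unity, $f$ is, modulo $O(\hbar^\infty)$, a sum of polynomially many pieces $f_z$. Each is localized to a ball of radius $\hbar^{1/2-2C_0\eta}$ about some $z\in S^*\hat\Sigma$. Egorov's theorem for small multiples of the Ehrenfest time shows that $U^{l_1}f_z$ is obtained from $f$ by an operator with symbol in $S_{(1-\eta)/2}$. That symbol is supported in the $\rho/2$-ball about $\Theta^{l_1}z$. Hence $U^{l_1}f_z$ is localized to $\{x_1\in\Omega\}$.

Quantize the charts by microlocally unitary Fourier integral operators. In each factor $U$, replace the phase by its quadratic Taylor polynomial and the amplitude by its value at the center. On functions localized to the $\rho$-ball, the error has norm $O((\rho^3/\hbar)(\rho^2/\hbar)^C)=O(\hbar^{1/3})$ for small $\eta$. By (3.2), the resulting operator is a dilation in $x_1$ tensored with a unitary operator in $x_2$.

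Consequently, in the chart at $z$, the function $f_z$ is supported in $\{x_1\in\Omega_+\}$ up to an error $\hbar^{1/4}\|f_z\|+O(\hbar^\infty)$, where $\Omega_+=\Omega/\Lambda_{l_1}$. This set is porous on scales $\hbar^{(1+\eta)/2}$ to $1$. Using $U^{-l_1}$ instead gives the same statement for $\hbar D_{x_1}$ and a set $\Omega_-$. Now (3.1) yields $\|f_z\|\le o(1)\|f_z\|+O(\hbar^\infty)$. Thus $f=O(\hbar^\infty)$, a contradiction. ∎

### 3.2. The resolvent and local decay

**Lemma 3.2.** *There is $K_1$ such that, for $\operatorname{Im}z>0$,*
$$\|r^{-1}(L+z^2)^{-1}P_c\,r^{-1}\|_{L^2\to L^2}\lesssim|z|^{-K_1}+|z|^{K_1}.$$

*Proof.* The weighted resolvent extends continuously to real $z=\sigma\ne0$, where it gives the outgoing solution [Me]. Let $\sigma>0$, and let $f$ be outgoing with $(L+\sigma^2)f=g$. We use a functional of the type in [CV, Da]; compare [RT].

In conformal polar coordinates $(\rho,\theta)$ on an end, the equation is
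$$(\Delta+\sigma^2\varpi+\mathcal V)f=\varpi g,$$
with symbols $\varpi=1+O(\rho^{-2})$ and $\mathcal V=O(\rho^{-4})$. For large $s$ and $C_1$, put
$$A=4R_1+C_1s/\sigma,\qquad \phi'=s\rho^{-1}(1-\rho^{-1/2})\big(1-\chi(2\rho/A)\big),\qquad \phi(R_1+1)=0.$$
Put $\omega=A^2\omega_0(\rho/A)$, where $\omega_0(l)=l^2$ for $l\le1$, $\omega_0'\approx l^{-2}$ for $l\ge1$, and $\omega_0'\le2\omega_0/l$.

Let $v$ be $e^\phi\rho^{1/2}f$ times a cutoff that rises from $0$ to $1$ on $[R_1,R_1+1]$. Then
$$
v''-2\phi'v'+\rho^{-2}v_{\theta\theta}+\mathcal Gv=\tilde g,\qquad \mathcal G=\sigma^2\varpi+\mathcal V+\phi'^2-\phi''+\frac1{4\rho^2},
$$
where $\tilde g$ contains $g$ and the commutator with the cutoff. For $\mathsf E=\int(|v'|^2-\rho^{-2}|v_\theta|^2+\mathcal G|v|^2)\,d\theta$, we compute
$$
(\omega\mathsf E)'=\int\Big[(\omega'+4\omega\phi')|v'|^2+\Big(\frac{2\omega}\rho-\omega'\Big)\frac{|v_\theta|^2}{\rho^2}+(\omega\mathcal G)'|v|^2+2\omega\operatorname{Re}(\tilde g\bar v')\Big]d\theta.
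$$
For large $R_1,s,C_1$,
$$(\omega\mathcal G)'\gtrsim\sigma^2\omega'+s^2\rho^{-3/2}1_{\rho\le A}.$$
For $\rho\le A$ this is a direct calculation with $\omega=\rho^2$. For $\rho\ge A$ it follows from $\sigma A\ge C_1s$.

The radiation condition and Green's formula bound $\liminf_{\rho\to\infty}\omega\mathsf E$ by $CA^2e^{2\phi(\infty)}\sigma|\int g\bar f|$. Integrating, we obtain
$$
e^{cs}\|f\|_{L^2(2R_1\le r\le3R_1)}+\sigma\|r^{-1}f\|_{L^2(r\ge2R_1)}
\lesssim\|f\|_{H^1(r\le2R_1)}+(2A)^{s+C}\langle\sigma\rangle\Big(\|rg\|+\Big|\int g\bar f\Big|^{1/2}\Big).
$$
Take $s=C_2\log(2+\sigma)$ with $C_2$ large. Lemma 3.1 then absorbs the first term on the right. Also $(2A)^s$ is polynomially bounded in $\sigma$ and $1/\sigma$. This proves the bound on the real axis.

Off the axis we have $\|(L+z^2)^{-1}P_c\|\lesssim(|z|\operatorname{Im}z)^{-1}$, which suffices away from a sector about the axis. In that sector, apply the maximum principle on $[\sigma/2,2\sigma]+i[0,\sigma]$ to the weighted resolvent multiplied by $(z-\sigma/2)(z-2\sigma)$. ∎

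**Lemma 3.3 (Local decay).** *Let $P=\partial_\tau^2-\mathcal L$. There are $K\le K'$ such that the forward solution of $PG=S$, with $S$ compactly supported, satisfies*
$$
|\partial^{\le2}\partial_\tau^KP_cG(\tau)|\lesssim r^{10}\int_{-\infty}^{\tau+2}\langle\tau-\sigma\rangle^{-9/8}\|r^{5/4}\partial^{\le K'}S(\sigma)\|_{L^2}\,d\sigma .
$$

*Proof.* By a partition of unity in time, assume that $S$ is supported in $0\le\tau\le2$. Replace $G,S$ by $P_cG,P_cS$. For a general source, Lemma 3.2 and Plancherel's theorem give
$$
\|r^{-1}\partial_\tau^{K_1}P_cG\|_{L^2L^2}\lesssim\|r\,\partial_\tau^{\le2K_1}S\|_{L^2L^2}.\tag{3.3}
$$
Space derivatives are recovered from $\mathcal LG=\partial_\tau^2G-S$.

Let $\mathsf A$ be a vector field equal to $y\cdot\nabla$ on the ends, and let $\mathsf S=\tau\partial_\tau+\mathsf A$. By (2.1),
$$P\,\mathsf S^lG=(\mathsf S+2)^lS+\sum_{i<l}\mathcal D_{li}\,\mathsf S^iG,$$
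where $\mathcal D_{li}$ is a second order spatial operator with coefficients $O(r^{-2})$. Since $\langle(\tau\partial_\tau)^lG,Y_j\rangle=0$, the discrete part of $\mathsf S^lG$ is a sum of pairings of the $\mathsf S^iG$, $i<l$, with rapidly decreasing functions.

Thus (3.3) applies inductively to $\mathsf S^lG$, with more time derivatives at each step. Take $l\le9$, and use $\tau\partial_\tau=\mathsf S-\mathsf A$ and the Sobolev inequality. For some $K,K'$ we get
$$|\partial^{\le2}\partial_\tau^KG|\lesssim r^{10}\langle\tau\rangle^{-9}\|r^{10}\partial^{\le K'}S\|_{L^1L^2}.$$
The spectral theorem also bounds the left side by $\|\partial^{\le K'}S\|_{L^1L^2}$. Split the original source at $r\approx\langle\tau\rangle^{9/10}$. Use the first bound for the inner part and the second for the outer part. Each gives the factor $\langle\tau\rangle^{-9/8}$. ∎

We now fix
$$
\kappa_0=\frac1{80(K+2)},\qquad \kappa_1=\frac{\kappa_0}4,\qquad \kappa=\frac{\kappa_1}{20},\qquad \varrho(t)=10\langle t\rangle^\kappa.
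$$
We may assume $\delta\le\kappa/100$. Put $i_0=K'+20$ and take $N\ge3i_0/\delta+10$.

## 4. Pointwise estimates for the Cauchy problem

We work in the plane of one end. Throughout this section $p$ and $\xi$ vanish for $t\le0$, and for a small $\varepsilon_1$,
$$
|p^{(i)}|\lesssim_i\varepsilon_1\lambda\quad(i\ge1),\qquad |\ell|+|\alpha|\le\varepsilon_1/\log(2+t).\tag{4.1}
$$

### 4.1. Distributed sources

Let $\mathfrak F=\langle t\rangle^{7\delta}\big(\langle t\rangle^{-1}\langle y\rangle^{-2}+\langle t\rangle^{-2}u^{-1}\big)$ in the cone, and $\mathfrak F=0$ outside. Define
$$
\mathcal K_if(t,x)=\int_{\mathbb R^2}\int_0^\infty\frac{f(s,x')\,d\sigma\,dx'}{\sigma^{1/2}\langle\sigma\rangle^{i}(t-s)^{1/2}},\qquad s=t-\sigma-|x-x'|.
$$
We write $y',u'$ for the values of $y,u$ at $(s,x')$.

**Lemma 4.1.** *For $i=1,2$ one has $|\partial^iE*f|\lesssim\mathcal K_i|\partial^{\le i}f|$. In the cone,*
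$$
\mathcal K_1\mathfrak F\lesssim\langle y\rangle^{-1/2}u^{8\delta-1}.\tag{4.2}
$$
*If $1\le M\le t$ and the integral is restricted to $\{t-s\gtrsim M\}\cup\{|y'|\gtrsim M\}$, then $\langle y\rangle^{-1/2}$ may be replaced by $M^{-1/2}$. If $|\partial^{\le1}f|\le\mathfrak F$, then $|\bar\partial(E*f)|\lesssim\langle t\rangle^{-1}$ in the wave zone.*

*Proof.* Split $E$ smoothly at $\sigma\approx1$. Put the derivatives on $f$ near the light cone and on $E$ elsewhere. This proves the first claim.

With $(\tau,z)=(t-s,x-x')$ and $\omega=x/|x|$, we have
$$
\nabla E+\omega\,\partial_\tau E=\partial_\tau\big((\omega-z/\tau)E\big)-zE/\tau^2,\qquad |\omega-z/\tau|^2\le\frac{2(\tau-\omega\cdot z)}\tau\le\frac{2u}\tau .
$$
So for $\bar\partial$ the kernel of $\mathcal K_1$ gains the factor $(u/(t-s))^{1/2}$. The region $t-s\le1$ contributes only $O(\langle t\rangle^{7\delta-2})$ in the wave zone.

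Put $\varpi=|x'|+|x-x'|-|x|$. Then $0\le\varpi\le2|x'|$ and $u=u'+\sigma+\varpi$.

Consider the first term of $\mathfrak F$. It is dominated by the second unless $|y'|\le(s+R)/4$. In that case $u'\approx\langle s\rangle$, so $u\approx\sigma+\langle s\rangle$. At fixed $y'$ we have $|d\sigma/ds|\approx1$, and also $t-s\gtrsim|y-y'|$. The contribution is therefore at most
$$
Cu^{7\delta-1}\int_{|y'|\lesssim u}\langle y'\rangle^{-2}|y-y'|^{-1/2}dy'\lesssim u^{8\delta-1}\langle y\rangle^{-1/2}.
$$
Either restriction gives $M^{-1/2}$ instead. With the extra factor we get $u^{8\delta-1/2}\langle y\rangle^{-1}$.

For the second term, localize dyadically to $\langle s\rangle\approx S$. Write $|x'|=\varpi/2+l$ with $0\le l\le|x|$. Heron's formula gives
$$
dx'\lesssim\frac{|x'|\,|x-x'|\,dl\,d\varpi}{\sqrt{\varpi(\varpi+2|x|)\,l\,(|x|-l)}} .
$$
Use $t-s\approx t$ if $S\ll t$, and $t-s\ge|x-x'|$ otherwise. Integration in $l$ then bounds $(t-s)^{-1/2}dx'$ by $CS^{3/2}\langle t\rangle^{-1/2}\varpi^{-1/2}d\varpi$. In the wave zone it also bounds $(t-s)^{-1}dx'$ by $CS^{3/2}\langle t\rangle^{-1}\varpi^{-1/2}d\varpi$.

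It remains to integrate $\sigma^{-1/2}\langle\sigma\rangle^{-1}\varpi^{-1/2}/u'$ in $\sigma$ and $\varpi$, with $\varpi,u'\lesssim S$. The result is $O(u^{-1/2}\log2u)$ in general, and $O(u^{-3/2}S^{1/2}\log2S)$ if $S\ll u$. Multiply by $S^{7\delta-1/2}$ and sum over $S$. We obtain $\langle t\rangle^{-1/2}u^{8\delta-1}$, or $\langle t\rangle^{-1}u^{8\delta-1/2}$ with the extra factor. ∎

### 4.2. The field of the moving core

For $y\ne0$ and $\zeta\ge0$, define $s$ and $D$ by
$$t-s=(|x-\xi(s)|^2+\zeta^2)^{1/2},\qquad D=t-s-\ell(s)\cdot(x-\xi(s)).$$
Then $D\approx t-s\approx|y|+\zeta$. If $e(s)$ is a smooth function of $p(s)$, set
$$
\Phi[e]=\lim_{\Lambda\to\infty}\Big(e(0)\log2\Lambda-\int_0^\Lambda\frac{e(s)}D\,d\zeta\Big).\tag{4.3}
$$
The integrand is the Liénard–Wiechert potential in three space dimensions, so $\Box\Phi[e]=0$ for $y\ne0$. Equivalently,
$$\partial\Phi[e]=-2\pi\int e(s)\,(\partial E)(t-s,x-\xi(s))\,ds.$$

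With $a,c$ from (2.3), put $\Phi=\Phi[a/\gamma]+\nabla\cdot\Phi[c/\gamma]$. A superscript $T$ refers to the uniform motion with parameter $p(T)$ and center $\xi^T(t)=\xi(T)+(t-T)\ell(T)$. Thus $\varphi^T(t,x)=\varphi_{p(T)}(x-\xi^T(t))$. We write $\Phi^T$ for its first two terms in (2.3), and $\Psi^T$ for its last term. For $|x|\ge t$ we have $\Phi=\Phi^0$.

**Lemma 4.2.** *In the cone, for $|y|\ge1$ and $i\ge1$, one has $|\partial^i(\Phi-\Phi^T)|\lesssim\varepsilon_1\mathfrak w$ at $t=T$. In the wave zone, $|\bar\partial(\Phi-\Phi^0)|\lesssim\varepsilon_1\langle t\rangle^{-1}$.*

*Proof.* Put $\hat y=x-\xi(s)-(t-s)\ell(s)$. Then
$$e/D=e\gamma\,(|B\hat y|^2+\zeta^2)^{-1/2},$$
with the parameters evaluated at $s$. All derivatives of $s(t,x,\zeta)$ are bounded, and $\partial_s\hat y=-(t-s)\ell'(s)$. Hence $\partial^i(e/D)$ equals the derivative taken at fixed $s$, plus $O(\varepsilon_1\lambda(s)1_{s>0}/D)$.

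In the first part, replace $(p(s),\hat y)$ by $(p(t),y)$. The integral becomes that of the uniform motion. The error in the integrand is $O(D^{-2}\operatorname{osc}_{[s,t]}p)$. This oscillation is $O(\varepsilon_1\lambda(t)(t-s))$ for $s\ge t/2$ and is always $O(\varepsilon_1)$. The total error is thus $O(\varepsilon_1/\langle t\rangle)$.

For the second part, let $s_0=s|_{\zeta=0}$, which is comparable to $t-|x|$. Changing variables from $\zeta$ to $s$ gives the bound
$$
\varepsilon_1\int_0^{s_0}\lambda(s)(s_0-s)^{-1/2}(t-s)^{-1/2}ds\lesssim\varepsilon_1\mathfrak w,
$$
as one sees by splitting at $s_0/2$.

In the wave zone and for $s\ge0$,
$$\bar\partial s=\frac{(t-s)x/|x|-x+\xi(s)}{D}=O(u/\langle t\rangle).$$
So when one derivative is $\bar\partial$, the second part gains $u/\langle t\rangle$. Since $\partial(\Phi^T-\Phi^0)=O(\varepsilon_1/\langle t\rangle)$ there, the last claim follows. ∎

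For large $T$ write $\varrho=\varrho(T)$ and
$$
\mathcal If=\int_\varrho^\infty f(T-\sigma)\frac{d\sigma}\sigma,\qquad \mathcal E=\varepsilon_1^2\lambda(T)+\varepsilon_1T^{-1-\kappa/4}.
$$

**Lemma 4.3.** *Assume also that $|p^{(i)}|\lesssim\varepsilon_1\langle t\rangle^{-1-\kappa_1}$ for $i\ge2$. At $t=T$, on the curve $|By|=\varrho$, one has $|\partial(\Phi-\Phi^T)|\lesssim\varepsilon_1\lambda\log T$. The means over the angle of $By$ satisfy*
$$
\begin{aligned}
\operatorname{mean}\nabla(\Phi-\Phi^T)&=a_j\big(\tfrac12\mathcal I\ell'+c_1\ell'(T)\big)+O(\mathcal E),\\
\operatorname{mean}\partial_t(\Phi-\Phi^T)&=-\mathcal I\alpha_j'+c_2\alpha_j'(T)+O(\mathcal E),
\end{aligned}\tag{4.4}
$$
*with absolute constants $c_1,c_2$.*

*Proof.* The extra hypothesis implies
$$
\int_0^\infty p'(T-\sigma)k(\sigma)\,d\sigma=p'(T)\int_0^\infty k+O(\mathcal E)\qquad\text{if }|k|\lesssim\varrho\langle\sigma\rangle^{-2}.\tag{4.5}
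$$
First consider $\Phi[e]$ with $e=a/\gamma$. Put $\sigma=T-s$ and $d=\xi-\xi^T$. Split the source with $\chi(\sigma/\varrho)$.

For the part with $\sigma\le3\varrho$, rescale spacetime by $\varrho$. By (4.3), the gradient of the rescaled field is a $C^2$ function of the rescaled trajectory and charge, taken in $C^4$. On this interval, $d$ and $e-e(T)$ equal $\ell'(T)\sigma^2/2$ and $-e'(T)\sigma$, up to $O(\varepsilon_1\varrho^4T^{-1-\kappa_1})$ in the rescaled norms. The contribution is therefore $\mathcal C(p(T),y/\varrho)\,p'(T)+O(\mathcal E)$, with $\mathcal C$ smooth. Replacing $p(T)$ by $0$ costs $O(\mathcal E)$. By $O(2)$ symmetry, the two means are then constant multiples of $a_j\ell'$ and $\alpha_j'$.

For the part with $\sigma\ge2\varrho$, the kernel $E_0=2\pi E$ is smooth and $\partial^iE_0=O(\sigma^{-1-i})$. Let
$$\omega(s)=|(\ell,\alpha)(s)-(\ell,\alpha)(T)|+|d(s)|/\sigma.$$
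For $s\ge T/2$ we have $\omega\lesssim\varepsilon_1\lambda(T)\sigma$. For $s\le T/2$ we have $\omega\lesssim\varepsilon_1/\log T+|(\ell,\alpha)(s)|$. Hence
$$
\int\omega\,\sigma^{-2}ds\lesssim\varepsilon_1\lambda\log T,\qquad \int\omega\Big(\omega+\frac{\varepsilon_1}{\log T}\Big)\sigma^{-2}ds\lesssim\varepsilon_1^2\lambda .
$$
The first bound gives the pointwise claim. By the second bound and Taylor's formula, this part equals
$$
-\int\chi(\sigma/\varrho)\big[(\alpha_j(s)-\alpha_j(T))\,\partial E_0-a_j\,d(s)\cdot\nabla\partial E_0\big](\sigma,By)\,ds+O(\mathcal E).
$$
The angular mean of $\nabla E_0$ is zero. That of $\partial_i\partial_lE_0$ is $\frac12\delta_{il}\partial_t^2E_0$. Integrating by parts in $s$, we find that the two means are
$$\frac{a_j}2\int(\chi d)''E_0\,ds\qquad\text{and}\qquad-\int\big(\chi\,(\alpha_j-\alpha_j(T))\big)'E_0\,ds.$$
The terms with derivatives of $\chi$ give constant multiples of $a_j\ell'(T)$ and $\alpha_j'(T)$, up to $O(\mathcal E)$. By (4.5), so does replacing $\chi E_0$ by $\sigma^{-1}1_{\sigma\ge\varrho}$. The constants are independent of $\varrho$ by scaling.

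The term $\nabla\cdot\Phi[c/\gamma]$ has one more derivative. The same splitting bounds its contribution by $C\varepsilon_1(\lambda/\varrho+T^{-2})\lesssim\mathcal E$. ∎

**Lemma 4.4.** *Let $k_c(t)=1/(t+c)$ with $c>0$. If $g+k_c*g=f$ on $[0,T]$ and $|f|\le\lambda$, then $|g|\lesssim\lambda$ and $|\int_0^tg|\lesssim1/\log(2+t)$. If $T=\infty$, then $\log t\int_0^tg\to\int_0^\infty f$, uniformly in such $f$.*

*Proof.* The Laplace transform of $k_c$ is $\hat k(z)=\int_0^\infty e^{-cs}(z+s)^{-1}ds$. The function $1+\hat k$ has no zero off $(-\infty,0]$. Also $\hat k\sim-\log z$ at $0$, and $\hat k=O(1/z)$ at infinity. Deforming the inversion contour gives $g=f-\mathsf r*f$, where
$$
\mathsf r(t)=\int_0^\infty\frac{e^{-(t+c)s}\,ds}{|1+\hat k(-s+i0)|^2}.
$$
Thus $0\le\mathsf r\lesssim\lambda$, $\int_0^\infty\mathsf r=1$, and $\mathsf R(t):=\int_t^\infty\mathsf r\sim1/\log t$. Now use $\lambda*\lambda\lesssim\lambda$ and $\int_0^tg=\mathsf R*f$, splitting the last convolution at $t/2$. ∎

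## 5. Energy estimates

### 5.1. Bootstrap assumptions

On each end define
$$\Psi=\theta\,\Psi_{p(t)}(y)+(1-\theta)\Psi_0(x),$$
where $\theta=\theta(|x|/(t+R))$ equals $1$ on $[0,1/4]$ and vanishes on $[1/2,\infty)$. Let $\tilde v=\varphi-\Phi-\Psi-b_j$, and let $\bar v(t)$ be its mean over $2\le|y|\le3$. Put
$$v=\chi(|y|)(\tilde v-\bar v)+\bar v .$$
This function is defined on the whole plane, is supported in the cone, and equals $\tilde v$ for $|y|\ge3$.

Let $\varepsilon_1=A_0\varepsilon$. We assume that on $[0,T_*]$,
$$
|p'|\le\varepsilon_1\lambda,\qquad |\ell|+|\alpha|\le\varepsilon_1/\log(2+t),\tag{5.1}
$$
$$
r^{-1}|\psi|+|\nabla\psi|+|\nabla^2\psi|\le\varepsilon_1\langle t\rangle^{\delta-1},\qquad |\partial^{\le1}\partial_t\psi|\le\varepsilon_1\lambda\qquad(r\le\varrho),\tag{5.2}
$$
$$
|\partial v|+|\partial^2v|\le\varepsilon_1\mathfrak w\quad(|y|\ge\varrho/2),\qquad |\bar\partial v|\le\varepsilon_1\langle t\rangle^{-1}\quad\text{(wave zone)},\tag{5.3}
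$$
$$
|\mathsf b(t)|\le\varepsilon\langle t\rangle^{-3/2}.\tag{5.4}
$$
The vector $\mathsf b(t)\in\mathbb R^I$ of unstable coefficients is defined in Section 6.1.

We shall choose a large time $T_0$, then a large $A_0$, then a small $\varepsilon_0$. Implicit constants do not depend on these choices. By local theory, (5.1)–(5.3) hold on $[0,T_0]$ with $C(T_0)\varepsilon$ in place of $\varepsilon_1$. So a gain of $\langle t\rangle^{-\delta/2}$ or of $\varepsilon_1$ in an estimate allows us to replace $\varepsilon_1$ by
$$\varepsilon_*=C(T_0)\varepsilon+\varepsilon_1T_0^{-\delta/2}+\varepsilon_1^2\ll\varepsilon_1 .$$

By (2.4), (5.1) and (5.2), the assumption (4.1) holds, since extra derivatives fall on $\rho_0$. The moment conditions on $\rho_0$ give
$$
|\langle\psi,Z\rangle|=|\tilde q-\rho_0*\tilde q|\lesssim\varepsilon_1\lambda.\tag{5.5}
$$
On the ends, $\partial_pW_p=O(\log2r)$ and $\nabla\partial_pW_p=O(1/r)$. At $t=T$ we have $\partial_tW=(\partial_t+\ell\cdot\nabla)(\varphi-\varphi^T)$. Use (5.2) for $r\le\varrho$, and use (5.3) and Lemma 4.2 for $r\ge\varrho$. In the cone this gives
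$$
|\partial\psi|+|\partial^2\psi|\lesssim\varepsilon_1\langle t\rangle^\delta\mathfrak w,\qquad |\partial\partial_tW|\lesssim\varepsilon_1\mathfrak w,\qquad |\partial\varphi|+|\partial^2\varphi|\lesssim r^{-1}+\mathfrak w.\tag{5.6}
$$
Moreover $|\partial W|+|\partial^2W|\lesssim\varepsilon_1$ everywhere, and $|W|+\langle t\rangle|\partial_tW|\lesssim\varepsilon_1$ for $r\le2$.

### 5.2. The top order energy

**Lemma 5.1.** *Under (5.1)–(5.3), $|\partial^iW|\lesssim\varepsilon_1\langle t\rangle$ in the cone for $1\le i\le N-1$.*

*Proof.* We work in $r\le3(t+R)$. Outside the cone, $W=\varphi^0(y+\xi)-\varphi^0(y)$. There (5.6) holds for $W$ and $\varphi$, and all boundary terms below are $O(\varepsilon_1^2)$.

Let $\mathcal N(t)$ be the sum of the spacetime $L^2$ norms, over the times $[t-1,t]$, of $\partial^iW$ for $1\le i\le N+1$ and of $W1_{r\le2}$. It suffices to prove $\mathcal N\lesssim\varepsilon_1\langle t\rangle$.

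The equation is the Euler–Lagrange equation of the area density $\mathcal A(\cdot,\ell,W,\partial W)$. On the ends $\mathcal A=(1+\partial^\mu\varphi\partial_\mu\varphi)^{1/2}$. There it does not depend on $W$ itself, and its third derivatives in $\partial W$ are $O(|\partial\varphi|)$.

Let $f=\partial\partial_tW$, together with $\partial_tW$ on $\{r\le2\}$. For $1\le l\le N$, the function $\partial_t^lW$ solves the equation linearized at $W$, with a remainder $\mathcal R_l$. Each term of $\mathcal R_l$ contains either a derivative of $\ell$ or at least two factors $f$. At most $l-1$ derivatives fall on the factors $f$.

Apply the Gagliardo–Nirenberg product inequality on unit spacetime cubes, and sum over the cubes. Since $(r^{-1}+\mathfrak w)\mathfrak w\lesssim\langle t\rangle^{-1}$, (5.6) and (4.1) give
$$
\|\mathcal R_l\|_{L^2([t-1,t];L^2)}\lesssim\varepsilon_1\langle t\rangle^{-1}\mathcal N(t)+\varepsilon_1 .
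$$
For the same reason, the time derivatives of the coefficients of the linearized Lagrangian are $O(\varepsilon_1/\langle t\rangle)$. Its Hamiltonian is bounded below by $c\|\partial\partial_t^lW\|^2-C\|\partial_t^lW\|^2_{L^2(r\le2)}$. By interpolation, the negative term is at most $\eta\mathcal N^2+C_\eta\varepsilon_1^2$ for any $\eta>0$.

Finally, $\mathcal LW-\partial_t^2W$ consists of terms linear in $(\ell,\ell')$ and terms at least quadratic in $(\ell,\ell',W,\partial W,\partial^2W)$. Undifferentiated factors $W$ occur only on the core. The derivatives of these terms up to order $N-1$ have norm $O(\varepsilon_1\mathcal N+\varepsilon_1\langle t\rangle)$. Interior elliptic estimates and induction on the number of space derivatives give
$$
\mathcal N\lesssim\sum_{l=1}^N\|\partial\partial_t^lW\|_{L^2([t-1,t];L^2)}+\varepsilon_1\langle t\rangle .
$$
Combining this with the energy identity, we obtain
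$$
\mathcal N(t)^2\lesssim\varepsilon_1^2\langle t\rangle^2+\int_0^t\big(\varepsilon_1\langle s\rangle^{-1}\mathcal N^2+\varepsilon_1\mathcal N\big)ds .
$$
Gronwall's inequality completes the proof. ∎

Interpolate on unit cubes between Lemma 5.1 and the bounds (5.6), (5.3) and Lemma 4.2. By the choice of $N$,
$$
|\partial^i\psi|\lesssim\varepsilon_1\langle t\rangle^{2\delta}\mathfrak w\quad(1\le i\le i_0),\qquad |\partial^{\le i_0}\bar\partial(\varphi-\varphi^0)|\lesssim\varepsilon_1\langle t\rangle^{\delta-1}\quad\text{(wave zone)}.\tag{5.7}
$$
The first bound also holds for $\partial^i(\varphi-\varphi^T)$ at $t=T$.

### 5.3. Estimates on the ends

**Lemma 5.2 (Improvement of (5.3)).** *In the cone,*
$$
|\partial v|+|\partial^2v|\lesssim\varepsilon_*\langle y\rangle^{-1/2}u^{8\delta-1},\tag{5.8}
$$
*and (5.3) holds with $C\varepsilon_*$ in place of $\varepsilon_1$. Moreover, let $f_p=((\ell\cdot\nabla)^2-\Delta)(\chi\varphi_p)=O(\langle y\rangle^{-4})$. Then, in the cone,*
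$$
\big|\partial^{\le i_0-2}\big(\Box(\chi\varphi)-f_{p(t)}(y)\big)\big|\lesssim\varepsilon_1\mathfrak F .\tag{5.9}
$$

*Proof.* The following bounds hold with $i_0-2$ derivatives. Outside the wave zone, for $|y|\ge2$ and $t=T$, (5.7) gives
$$Q(\varphi)-Q(\varphi^T)=O(\varepsilon_1\langle t\rangle^{6\delta-1}r^{-2}).$$
Also $\Box\Psi^T=Q(\varphi^T)$, and $\Box(\Psi-\Psi^T)=O(\varepsilon_1\lambda r^{-2}\log2r)$. The cutoff terms are $O(\varepsilon_1\langle t\rangle^{2\delta-1})$ by (5.2), (5.7) and Lemma 4.2.

In the wave zone use $|\partial^\mu f\partial_\mu g|\lesssim|\bar\partial f||\partial g|+|\partial f||\bar\partial g|$. With (5.7), this gives
$$Q(\varphi)-Q(\varphi^0)=O(\varepsilon_1\langle t\rangle^{5\delta-2}u^{-1}).$$
There both $\Box\Psi$ and $f_p(y)$ differ from $Q(\varphi^0)$ by $O(\varepsilon_1\langle t\rangle^{-3})$.

This proves (5.9), and also $|\partial^{\le2}\Box v|\lesssim\varepsilon_1\langle t\rangle^{-\delta/2}\mathfrak F$. Lemma 4.1 now gives (5.8) and the bound on $\bar\partial v$. Since $16\delta\le\kappa$, the right side of (5.8) is $O(\varepsilon_*\mathfrak w)$ for $|y|\ge\varrho/2$. ∎

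## 6. Improved estimates near the core and proof of Theorem 1.1

### 6.1. The frozen frame and the unstable modes

Fix $T\le T_*$ and freeze the parameters at time $T$. Let $F_T=F+W_{(0,\alpha,h)}n$. For $t$ near $T$, reparametrize the membrane as
$$\xi^T(t)+B^{-1}(F_T+wn),\qquad\text{and put}\quad\tau=(t-T)/\gamma-\ell\cdot F_T .$$
On the ends, $w(t,y)=(\varphi-\varphi^T)(t,\xi^T(t)+B^{-1}y)$, and $(\tau,y)$ are inertial coordinates. By Lorentz invariance, the linearized operator is $P=\partial_\tau^2-\mathcal L$, where $\mathcal L$ belongs to $F_T$ and acts at fixed $\tau$. Note that $\partial_\tau=\gamma\partial_t$.

With $d=\xi-\xi^T$, Taylor's formula gives
$$
w=\mathcal T\big(\psi+W_{p(t)}-W_{p(T)}\big)+J_{Bd(t)}+\text{quadratic terms}.\tag{6.1}
$$
Here $\mathcal T$ is composition with a diffeomorphism followed by multiplication by a function. Both are independent of $t$ and are $O(\varepsilon_1)$-close to the identity on compact sets. On the ends, $\mathcal Tf(y)=f(B^{-1}y)$.

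For large $T$, let $M=T^{1/10}$ and consider the window $T-3M\le t\le T$, $r\lesssim M$. There the linear terms in (6.1) and their derivatives are $O(\varepsilon_1M^2/T)$. Hence, with derivatives,
$$
Pw\ \text{ and the quadratic terms in (6.1) are }\ O(\varepsilon_1^2T^{-8/5}).\tag{6.2}
$$

For a function $f$, let $\mathfrak B_t[f]_i$ be the flux through the slice $\{t=\mathrm{const}\}$ of the Wronskian current of $f$ and $e^{-\mu_i\tau}Y_i$. When $\ell=0$, it equals $e^{-\mu_i\tau}\langle\partial_\tau f+\mu_if,Y_i\rangle$. The function $e^{-\mu_i\tau}Y_i$ decays exponentially on each slice. By Green's formula, $\frac d{dt}\mathfrak B_t[f]_i$ is the pairing of this function with $\gamma^{-1}Pf$.

Define $\mathsf b(T)=\sum_i\mathfrak B_T[w]_i\,Y_i$. We identify the span of the $Y_i$ with $\mathbb R^I$ by an orthonormal frame depending smoothly on the parameters. Let $\mu$ be the positive matrix representing $\sqrt{\mathcal L}$ there.

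**Lemma 6.1.** *One has $\mathsf b'=\gamma^{-1}\mu\,\mathsf b+O(\varepsilon_1^2\langle t\rangle^{4\delta-2})$.*

*Proof.* Let $0\le T-t\le1$. Write $w^T$ and $w^t$ for the graph functions in the frames frozen at $T$ and at $t$. These functions and their derivatives are $O(\varepsilon_1\langle T\rangle^{2\delta-1}r^C)$ on all of $\Sigma$. Each equality below holds up to $O((T-t)\varepsilon_1^2\langle T\rangle^{4\delta-2}r^C)$.

First, $\mathfrak B_t[w^T]=\mathsf b(T)$, because $Pw^T$ is quadratic.

Second, $w^T=w^t+f$, where $f$ is the first variation of the family of uniformly moving solutions in the direction of the parameter change. This $f$ solves $Pf=0$ and is affine in time. Its flux is constant and tends to zero as time tends to infinity, so the flux vanishes.

Third, $\mathfrak B_t[w^t]=e^{(T-t)\mu/\gamma}\mathsf b(t)$, since the two frames differ by $O((T-t)\varepsilon_1\lambda)$. Combine the three relations and let $t\to T$. ∎

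### 6.2. Slow variation

**Lemma 6.2.** *Under (5.1)–(5.4),*
$$
|p^{(i)}|\lesssim\varepsilon_1\langle t\rangle^{-1-\kappa_1}\quad(i\ge2),\qquad |\partial^{\le2}\partial_t\psi|\lesssim\varepsilon_1\langle t\rangle^{-1-\kappa_1}r^{10}\quad(r\le50\langle t\rangle^{1/20}).
$$

*Proof.* We may assume that $T$ is large. Put $\eta=\varepsilon_1T^{8\delta-1}$ and $g=\partial_\tau^2w$. By (6.1) and (5.7), $g=O(\eta)$ in the window. This bound and those of Steps 1 and 2 hold with all the derivatives that Lemma 3.3 requires.

*Step 1: the incoming field is small.* On each end put $g_j=\partial_\tau^2(\chi\varphi)$. It is defined on the whole plane for all $t\le T$, and it equals $g$ in the window for $r\ge4$. We have $\partial^2g_j=\partial^2E*\Box g_j$. Indeed, this identity holds for the static solution, and $\chi\varphi$ differs from the static solution only in the cone.

The field $\partial_\tau$ annihilates the frozen profile. So (5.9) gives, in the causal past of the window,
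$$
|\Box g_j(s,x')|\lesssim\varepsilon_1\mathfrak F+\varepsilon_1^2\min\Big(1,\frac{T-s}T\Big)^2\langle y'\rangle^{-4}.
$$
The points of this past that lie outside the cone have $T-s\gtrsim T$, so they are covered by the last term.

Replace the exponent $2$ by $3/2$, and use $T-s\lesssim M+\sigma+|y'|$. Then $\mathcal K_2$ of the last term is $O(\varepsilon_1^2(M/T)^{3/2})$, which is $O(\eta M^{-1/2})$.

Let $\theta_M$ be a cutoff at scale $M$. It equals $1$ for $t\ge T-M$, $r\le M$, and it vanishes if $t\le T-2M$ or $r\ge2M$. Put $g_j^{\rm out}=E*(\theta_M\Box g_j)$. Lemma 4.1 gives, in the window,
$$
|\partial^2g_j|+|\partial^2g_j^{\rm out}|\lesssim\eta r^{-1/2},\qquad |\partial^2(g_j-g_j^{\rm out})|\lesssim\eta M^{-1/2}\quad(t\ge T-M/2).\tag{6.3}
$$

*Step 2: a forward solution.* With $\chi_1=\chi(r/2)$, set
$$G=\partial_\tau^2\big[(1-\chi_1)\theta_Mg+\chi_1g^{\rm out}\big],\qquad S=PG .$$
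For $t\le T$, both are supported in $t\ge T-2M$, $r\lesssim M$. Where $\chi_1=1$,
$$S=\partial_\tau^2\big[\theta_MPg-\theta_M(P-\Box)g+(P-\Box)g^{\rm out}\big].$$
Where $\theta_M=1$, we have $G=\partial_\tau^2[g-\chi_1(g_j-g_j^{\rm out})]$ and $\Box(g_j-g_j^{\rm out})=0$. Hence (2.1), (6.2) and (6.3) give
$$
|S|\lesssim\eta r^{-5/2},\qquad |S|\lesssim\eta M^{-1/2}r^{-2}\quad(t\ge T-M/2).\tag{6.4}
$$
Extend $S$ to $t\le T+1$ by a higher order reflection and a cutoff, keeping these bounds. By finite propagation speed, the forward solution still equals $G$ for $t\le T$.

By (6.4), $\|r^{5/4}S\|_{L^2}$ is always $O(\eta)$, and it is $O(\eta M^{-1/4})$ for $\tau\ge-M/3$. Lemma 3.3 yields
$$
|\partial^{\le2}\partial_\tau^KP_cG|\lesssim\eta M^{-1/8}r^{10}\qquad(T-M/8\le t\le T,\ r\le M).\tag{6.5}
$$

*Step 3: the discrete part.* For $l\le K+2$, put $s_i=\langle\partial_\tau^lS,Y_i\rangle$. Then
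$$
2\mu_i\langle\partial_\tau^lG,Y_i\rangle=e^{\mu_i\tau}\int_{\mathbb R}e^{-\mu_i\sigma}s_i\,d\sigma-\int_{\mathbb R}e^{-\mu_i|\tau-\sigma|}s_i\,d\sigma .
$$
Up to $O(\eta M^{-1/2})$, the first integral equals $\mathfrak B_T[\partial_\tau^lG]_i$, by Green's formula. To the same accuracy, this equals $\mathfrak B_T[\partial_\tau^{l+4}w]_i$ by (6.3), and then $\mu_i^{l+4}\mathfrak B_T[w]_i$ by (6.2).

So (5.4) and (6.4) bound the right side by $C\eta M^{-1/2}(1+e^{\mu_i\tau})$ for $\tau\ge-M/4$. Since $e^{\mu_i\tau}Y_i$ is bounded for $t\le T$, (6.5) holds without $P_c$. By (6.3), it then holds for $\partial^{\le2}\partial_\tau^{K+2}g$.

*Step 4: interpolation in time.* Apply the Landau–Kolmogorov inequality to $g$ on $[T-M/8,T]$. At $t=T$ it gives
$$
|\partial^{\le2}\partial_t^3w|\lesssim\eta T^{-\kappa_0}r^{10}.\tag{6.6}
$$
Apply $\mathcal T^{-1}\partial_t^3$ to (6.1) and pair with $Z$. By (2.4),
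$$|\tilde q'''(T)|\lesssim\eta T^{-\kappa_0}+\varepsilon_1\sup_{[T-2,T-1]}|\tilde q'''| .$$
Taking a weighted supremum in $T$ gives $|\tilde q'''|\lesssim\eta T^{-\kappa_0}$. The same bound follows for $q^{(i)}$, $i\ge3$. By (6.1), the estimate (6.6) then holds for $\psi$ as well.

Finally, interpolate on $[T/2,T]$ between $\psi$ and $\partial_t^3\psi$, and between $(\alpha,h)'$ and $(\alpha,h)'''$. The gain is at least $T^{8\delta-\kappa_0/3}\le T^{-\kappa_1}$. ∎

### 6.3. The equations of motion

**Lemma 6.3 (Improvement of (5.1) and (5.2)).** *Under (5.1)–(5.4), the bounds (5.1) and (5.2) hold with $C\varepsilon_*$ in place of $\varepsilon_1$.*

*Proof.* Let $T$ be large, and work at $t=T$ in $r\le4\varrho$. Write (6.2) in the coordinate $t$. The operator $\mathcal L$ at fixed $\tau$ differs from $\mathcal L$ at fixed $t$ by $O(|\ell|)\partial\partial_t+O(|\ell|r^{-3})\partial_t$. Hence (6.1) and Lemma 6.2 give
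$$
\mathcal Lw=J_{\ell'}+O\Big(\frac{\varepsilon_1^2\lambda}{r\log T}\Big)+O(\varepsilon_1T^{-1-\kappa_1}r^{10}).\tag{6.7}
$$
By (5.8), $\partial(\varphi-\varphi^T)=\partial(\Phi-\Phi^T)+O(\mathcal E)$ for $r\approx\varrho$.

*The velocity.* For $e\in V$ we have $J_e=-a\,e\cdot y/r^2+O(r^{-2})$ on each end. The flux of $J_e$ through a circle in an end vanishes, since $\mathcal LJ_e=0$, $\mathcal L1=0$ there, and $J_e$ decays. Multiply (6.7) by $J_e$ and integrate over $r\le\varrho$. By Green's formula,
$$
\pi\sum a_j^2\,\log\varrho\ \,e\cdot\ell'+\mathcal C_0(e,\ell')=-2\pi\sum_ja_j\operatorname{mean}_{r=\varrho}(e\cdot\nabla w_j)+O(\mathcal E).
$$
Here $w_j$ is $w$ on the $j$-th end, and $\mathcal C_0$ is the symmetric form given by the finite part of $\langle J_e,J_{\tilde e}\rangle$ on $\Sigma$. We have replaced $a_j+\alpha_j$ by $a_j$, which is allowed because $|\alpha|\log T\lesssim\varepsilon_1$. By (4.4),
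$$
(\log\varrho+\mathsf C_1)\ell'+\mathcal I\ell'=O(\mathcal E),\tag{6.8}
$$
where $\mathsf C_1$ is a constant symmetric matrix on $V$.

*The shape.* Compute the mean of $\partial_tW$ on $|By|=\varrho$ in two ways. First use $W=W_p+\psi$, (2.3) and Lemma 6.2. Then use $\partial_tW=(\partial_t+\ell\cdot\nabla)(\varphi-\varphi^T)$ and Lemma 4.3. Equating the results,
$$
\alpha_j'\log\varrho+Db_j(0)\alpha'+h'\cdot n_j=-\mathcal I\alpha_j'+c_2\alpha_j'+O(\mathcal E).
$$
Green's formula for two Jacobi fields shows that $\tilde\alpha\cdot Db(0)\alpha$ is symmetric on $\mathcal U$. The vector $(h'\cdot n_j)_j$ is orthogonal to $\mathcal U$, and it determines $h'\in V^\perp$. Projecting onto $\mathcal U$ and $\mathcal U^\perp$, we get
$$
(\log\varrho+\mathsf C_2)\alpha'+\mathcal I\alpha'=O(\mathcal E),\qquad |h'|\lesssim|\alpha'|+\mathcal E,\tag{6.9}
$$
with $\mathsf C_2$ constant and symmetric.

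Let $g$ be a component of $\ell'$ or $\alpha'$ in an eigenbasis, with eigenvalue $c_*$. Put $c=e^{1-c_*}$. The kernel $k_c(\sigma)-\sigma^{-1}1_{\sigma\ge\varrho}$ has integral $\log(\varrho/c)$. So (4.5) turns (6.8) and (6.9) into
$$
g+k_c*g=O(\mathcal E).\tag{6.10}
$$
Together with the bounds on $[0,T_0]$, this makes the left side $O(\varepsilon_*\lambda)$ on $[0,T_*]$. Lemma 4.4 then improves (5.1).

*The remainder.* Lemma 6.2 improves the second bound in (5.2), because $10\kappa=\kappa_1/2$.

For the first bound, note that $|\nabla w|\lesssim\varepsilon_1/T$ on $2\varrho\le r\le4\varrho$. On each end, use a cutoff to join $w$ to its mean over this annulus. Apply (2.2) to the resulting function, recalling that $\mathcal L$ annihilates constants on the ends. By (5.5) and (6.1),
$$|\langle w,Z\rangle|\lesssim\varepsilon_1\lambda+\varepsilon_1\sup_{r\le3}|w|,$$
and the last term is absorbed. With (6.7) we obtain
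$$r^{-1}|w|+|\nabla w|\lesssim\varepsilon_1T^{\kappa\delta-1}\qquad(r\le2\varrho).$$
By (6.1), the same bound holds for $\psi$ on $r\le3\varrho/2$. Interpolation with (5.7) gives $|\nabla^2\psi|\lesssim\varepsilon_1T^{\delta/2-1}$ on $r\le\varrho$. This improves (5.2). ∎

### 6.4. Proof of Theorem 1.1

Let $\mathcal Y$ be spanned by the pairs $(Y_i,\mu_iY_i)$ for $\Sigma$, cut off at a large fixed radius.

*Existence.* The components of $\mathsf b(0)$ are $\langle W_1+\beta_1+\mu_i(W_0+\beta_0),Y_i\rangle$. Thus $\beta\mapsto\mathsf b(0)$ is an affine bijection, and $|\beta|\lesssim\varepsilon$ on the ball $\{|\mathsf b(0)|\le\varepsilon\}$. Choose $T_0,A_0,\varepsilon_0$ so that $C\varepsilon_*\le\varepsilon_1/2$. By Lemmas 5.2 and 6.3, the solution exists and satisfies (5.1)–(5.3) strictly for as long as (5.4) holds.

By Lemma 6.1, $|\mathsf b|$ has positive derivative whenever equality holds in (5.4). Suppose that equality were reached for every $\beta$ in the ball. The exit time would then be continuous in $\beta$ and zero on the boundary. The value of $\mathsf b/|\mathsf b|$ at the exit time would give a retraction of the ball onto its boundary, which is impossible. So some $\beta$ gives a global solution. The bounds (1.4) follow from (5.1), (5.2) and (5.6).

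*Uniqueness and Lipschitz dependence.* Take two solutions satisfying (1.4), with centers $\xi^1,\xi^2$, and fix constants $0<\eta_2\ll\eta_1\ll1$. While $|\xi^2-\xi^1|\le\eta_2$, write both as graphs along $n$ over $\xi^1+F$. Their difference $f$ has compact support in space. It solves a linear equation whose coefficients differ from those of $\partial_t^2-\mathcal L$ by $O(\eta_2)$, in $C^1$ for the principal part.

Put $f_\pm=(\langle\partial_tf\pm\mu_if,Y_i\rangle)_i$ and
$$\mathsf e[f]=\|\partial_tf\|^2-\langle\mathcal Lf,f\rangle+\eta_1^2\|f\|^2,\qquad \mathsf n=\mathsf e[P_cf]+|f_+|^2+|f_-|^2.$$
Then $\mathsf n$ is equivalent to the square of the $H^1\times L^2$ norm. Let $\tilde{\mathsf e}$ be $\mathsf e[f]$ with the usual correction for the perturbed principal part. We have
$$|\tilde{\mathsf e}'|\lesssim\eta_1\mathsf n,\qquad f_\pm'=\pm\mu f_\pm+O(\eta_1\mathsf n^{1/2}).$$
Set $\mathsf q=|f_+|^2-|f_-|^2-\tilde{\mathsf e}$. Whenever $\mathsf q\ge0$, it follows that $\mathsf n\lesssim|f_+|^2$ and $\mathsf q'\gtrsim\mathsf n\gtrsim\mathsf q$.

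Suppose that $\mathsf q(0)>0$. Translations are orthogonal to the $Y_i$, so (1.4) gives
$$|f_+|\lesssim\varepsilon+|\xi^2-\xi^1|^2,\qquad |\xi^2-\xi^1|\lesssim_{\eta_1}\varepsilon+\mathsf n^{1/2}.$$
Hence $|\xi^2-\xi^1|+\mathsf n^{1/2}\lesssim\varepsilon$. The comparison therefore continues for all time with $\mathsf q$ bounded, which contradicts its exponential growth.

Thus $\mathsf q(0)\le0$. The form $\mathsf q$ is positive definite on $\mathcal Y$ when the cutoff radius is large. It follows that $|\beta^2-\beta^1|$ is bounded by a constant times the $H^1\times L^2$ distance between the two pairs $(W_0,W_1)$.

*The drift.* By (6.10) and Lemma 4.4, $\ell(t)\log t=v_\infty+\varepsilon\,o(1)$ for some $v_\infty\in V$. Here and below, $o(1)$ refers to $t\to\infty$ and is uniform in the data. The limit in (1.5) is therefore $v_\infty$.

The $V$-component of the total momentum is conserved, because the flux through a large circle in the $j$-th end is parallel to $n_j$. At $t=0$ it equals $\mathcal P+O(\varepsilon^2)$. The core contributes $O(\varepsilon/\log T)$ at time $T$. On the ends the density is
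$$-\partial_t\varphi\,\nabla\varphi\,(1+\partial^\mu\varphi\partial_\mu\varphi)^{-1/2},$$
which vanishes outside the cone. With $\varphi^T$ in place of $\varphi$, the integral over the cone at time $T$ is $\pi\sum a_j^2\,\ell\log T+\varepsilon\,o(1)+O(\varepsilon^2)$.

The error in this replacement is $O(\int(|\mathcal R|/r+|\mathcal R|^2)\,dx)$, where $\mathcal R=\partial(\varphi-\varphi^T)$. By Lemma 4.2 and (5.8), the quadratic term is $O(\varepsilon^2\log T)$. The contributions of $v$ and $\Psi$ to the linear term are $\varepsilon\,o(1)$.

To treat $\Phi$, let $|x|/T$ lie in a compact subset of $(0,1)$. Split the source smoothly at $s\approx cT$, with $c$ small. Earlier times meet a smooth kernel and contribute $O(\varepsilon/(T\log T))$, as in Lemma 4.3. Later times contribute $O(\varepsilon\lambda(T))$, as in Lemma 4.2. Dominated convergence in $x/T$, with the majorant $\varepsilon\mathfrak w/r$, shows that the linear term is $\varepsilon\,o(1)$.

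We conclude that
$$\mathcal P=\pi\sum a_j^2\,v_\infty+\varepsilon\,o(1)+O(\varepsilon^2\log T).$$
Taking $T=1/\varepsilon$ proves (1.5). ∎
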